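\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Stochastic Flows for the Coupled KPZ Equation:\\
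Strong Completeness and Set Attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the periodic coupled KPZ equation, with any number of components, is strongly complete under the trilinear condition: outside a single null set, the solution is global for every initial condition. The same null set serves for a class of perturbations of the noise which may be anticipating and need not lie in the Cameron--Martin space. We also show that the flow of the slope has a pull-back set attractor whose radius has moments of all orders. Global existence was previously known only outside a null set depending on the initial condition. The proof uses a quantised feedback control to follow every large solution by one of finitely many forced equilibrium solutions.
\end{abstract}

\section{Introduction}
This paper concerns the stochastic flow of the system
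\begin{equation}\label{SBE}
\partial_t u=\partial_x^2u+\partial_x\Gamma(u,u)+\sqrt2\,\partial_x\xi+\partial_x\zeta,\qquad x\in\T=\R/\Z .
\end{equation}
Here $u$ takes values in $\R^d$, $\xi$ is an $\R^d$-valued space-time white noise, and $\zeta$ is a perturbation, equal to zero in the main case. The map $\Gamma:\R^d\times\R^d\to\R^d$ is bilinear, and we assume throughout the \emph{trilinear condition}
\begin{equation}\label{Tri}
(a,b,c)\mapsto\Gamma(a,b)\cdot c\quad\text{is symmetric in all three arguments.}\tag{Tri}
\end{equation}
For $\zeta=0$, the field $u=\partial_xh$ is the slope of a solution to the \emph{coupled KPZ equation}
$$\partial_th=\partial_x^2h+\Gamma(\partial_xh,\partial_xh)-\infty+\sqrt2\,\xi .$$
This is the basic continuum model for one-dimensional systems with several conserved quantities \cite{EK92,Spo14,BFS21}. Condition \eqref{Tri} says that the nonlinearity conserves the $L^2$ norm. It makes the law $\mu$ of mean-zero spatial white noise invariant.

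\subsection{Stochastic Flows}
An equation is \emph{weakly complete} if each initial condition almost surely gives a global solution. It is \emph{strongly complete} if almost surely all initial conditions do. The second property is needed to transport sets, to define set attractors, or to let the data depend on the noise.

For $d=1$, equation \eqref{SBE} with $\zeta=0$ is strongly complete, because of the Cole--Hopf transform and the maximum principle \cite{Hai13,GP17}. For $d\ge2$ neither tool is available in general. Funaki and Hoshino \cite{FH17} used the invariance of $\mu$ to obtain global solutions for $\mu$-almost every initial condition. The strong Feller property of Hairer and Mattingly \cite{HM18} then gives weak completeness.

Chemnitz, Engel and Scheutzow \cite{CES26} recently showed that such information does not imply strong completeness, even in the plane. They add to an Ornstein--Uhlenbeck process a rotation with angular velocity $\rho(r)$. This drift conserves the norm and the Gaussian measure, but for $\rho(r)=r^5$ some solutions almost surely explode. Equation \eqref{SBE} has the same structure in infinite dimensions, with Fourier modes that rotate at unbounded, amplitude-dependent speeds. We show that it nevertheless has no exceptional solutions.

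\subsection{Main results}
We write $\cC^\alpha$ for the H\"older--Besov spaces on $\T$. The state space $E$ consists of the mean-zero elements of $\cC^{-3/5}$. Solutions are the usual paracontrolled ones, and $\varphi$ is the local random dynamical system (RDS) they generate for $\zeta=0$; see Section \ref{sec:prelim}.

\begin{maintheorem}\label{thA}
Let $d\ge1$ and assume \eqref{Tri}. Almost surely, for every starting time, every initial condition in $E$ and every $\zeta\in L^\infty_{\rm loc}(\R;\cC^{-1/20})$, the solution to \eqref{SBE} is global. In particular, $\varphi$ is strongly complete.
\end{maintheorem}

The local existence time of $h$ depends only on $\partial_xh$, so the coupled KPZ equation is strongly complete on $\cC^{2/5}$ as well. The perturbation $\zeta$ may depend on the whole noise path and need not be square integrable.

\begin{maintheorem}\label{thB}
Under the same assumption, the following hold.
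\begin{enumerate}
\item[(a)] There are a constant $C$ and a tempered random variable $\varrho$ with moments of all orders such that, almost surely,
$$\|\varphi(t,\omega,u_0)\|_E\le\varrho(\theta_t\omega)\qquad\text{for all }u_0\in E\text{ and }t>C\,(1+\log^+\|u_0\|_E).$$
\item[(b)] The RDS $\varphi$ has a pull-back set attractor (cf.\ Definition \ref{def:attr}), whose radius has moments of all orders.
\end{enumerate}
\end{maintheorem}

Both theorems follow from one estimate, Proposition \ref{prop:key}. The only results on singular equations that we import are the local theory and the construction of the equilibrium solution.

\subsection{Absence of Shear-induced Blow-up}
The following count is only a heuristic, but it explains the proof. For one solution, keeping an amplitude $U$ during a unit of time has probability about $e^{-U^2}$. Exceptional solutions can be expected only if the flow produces at least $e^{U^2}$ distinguishable trajectories at that amplitude. In \cite{CES26}, the shear offers a new choice of angle after every time step of length $|\rho'(U)|^{-2/3}$. Comparing $|\rho'(U)|^{2/3}$ with $U^2$ gives the threshold $|\rho'(U)|\sim U^3$ found there.

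Now let $v$ be a smooth profile of amplitude $U$ in \eqref{SBE}. By \eqref{Tri}, the linearised nonlinearity $2\partial_x\Gamma(v,\cdot)$ has symmetric part $\Gamma(\partial_xv,\cdot)$. Only the modes with $k^2\lesssim U$ can be unstable, and they grow at rate $O(U)$. This gives about $e^{U^{3/2}}$ trajectories, which is too few.

To turn the count into a proof, we steer an equilibrium solution along an arbitrary given solution. Whenever a wavelet coefficient of the error reaches a threshold, we apply a kick that resets it. Each kick removes a fixed amount of energy from the error, so an energy estimate bounds the number of kicks by $U^{8/5}$. The resulting force depends on the noise and on the given solution, but it always belongs to a deterministic finite list. A union bound over this list finishes the argument.

\subsection{Outlook}
The proof needs an explicit equilibrium for the unperturbed equation. It says nothing about tensors that violate \eqref{Tri}, or about other noise covariances, unless a linear change of variables restores the form \eqref{SBE}. We also do not determine whether the attractor is a single point. Synchronization is known for $d=1$ \cite{Ros22}.

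\subsection{Related literature}
\emph{Strong Completeness for SDEs:} Sufficient conditions are given in \cite{Li94,SS17,LY25}. Counterexamples with bounded coefficients and with additive noise appear in \cite{LS11} and \cite{CES26}, respectively. Weighing the number of trajectories against one-point tail bounds is the idea behind chaining estimates for flows, see \cite{CSS00}.

\emph{The Coupled KPZ Equation:} The closest results are those of \cite{FH17,HM18} described above. They follow the invariant measure method of Bourgain \cite{Bou94} and of Da Prato and Debussche \cite{DD02}. Gubinelli and Perkowski \cite{GP20} solve the martingale problem for initial laws with an $L^2(\mu)$ density. All of these results concern one initial condition or one initial law at a time.

\emph{Global Flows for SPDEs:} Mourrat and Weber \cite{MW17} treat the $\Phi^4_3$ equation, and Esquivel and Weber \cite{EW26} the Allen--Cahn equation with multiplicative noise. Both equations have a strongly damping nonlinearity. Hairer and Rosati \cite{HR24} prove the analogue of Theorem \ref{thA} for the two-dimensional Navier--Stokes equations with space-time white noise. Their energy estimate closes because the relevant renormalisation constant diverges only logarithmically. For \eqref{SBE}, whose solutions are half a derivative rougher, the corresponding divergence is linear. Hairer and Zhao \cite{HZ25} obtain moment bounds uniform in time when the noise is weak at high frequencies. Definition \ref{def:tame} is related to their Lyapunov function. A recent overview is given in \cite{DY26}.

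\emph{Origin of the Tools:} Following a solution by feedback on finitely many modes goes back to determining modes and data assimilation \cite{FP67,AOT14}. Stabilisation with a finite data rate is classical in control theory \cite{NE04}. The exponent $3/2$ is the one in Ruelle's bound on entropy \cite{Rue82}; we reach it through the interpolation behind the refined Sobolev inequalities of \cite{GMO97}. Section \ref{sec:tails} combines Gross's argument \cite{Gro75} with the Feynman--Kac bound used for hydrodynamic limits \cite{KL99}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the results we cite. Section \ref{sec:reduction} states the key estimate and deduces Theorems \ref{thA} and \ref{thB}. Sections \ref{sec:tails} and \ref{sec:reg} contain its probabilistic and analytic ingredients, and Section \ref{sec:track} proves it.

\section{Preliminaries}\label{sec:prelim}
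In this section we fix notation and recall the local theory. Constants may always depend on $d$ and $\Gamma$.

\subsection{Function Spaces}
Let $\Delta_j$, $j\ge-1$, be the Littlewood--Paley blocks of \cite{BCD11}. We write $w_j=\Delta_jw$, and $M=2^j$ whenever $j$ is a block index. The space $\cC^\alpha$ is the closure of the smooth functions under $\|w\|_{\cC^\alpha}=\sup_jM^\alpha\|w_j\|_{L^\infty}$. We freely use Bernstein's inequalities and the bound $\|e^{t\partial_x^2}w_j\|_{L^p}\lesssim e^{-ctM^2}\|w_j\|_{L^p}$ for mean-zero $w$.

Products are split as $ab=a\prec b+a\circ b+a\succ b$. By \cite[Lemma 2.4]{GIP15}, the commutator $\mathsf C(a,b,c)=(a\prec b)\circ c-a\,(b\circ c)$ satisfies
\begin{equation}\label{comm}
\|\mathsf C(a,b,c)\|_{L^\infty}\lesssim\|a\|_{\cC^{1/3}}\|b\|_{\cC^{1/3}}\|c\|_{\cC^{-3/5}}.
\end{equation}

The periodised Meyer wavelets \cite{Mey92} give an orthonormal basis $(\psi_\lambda)$ of the mean-zero functions in $L^2(\T;\R^d)$. Generation $i\ge0$ has $d2^i$ elements. Their Fourier support lies in $2^i/3\le|k|\le2^{i+2}/3$, and the sum of their absolute values is $O(2^{i/2})$.

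\subsection{The Local RDS}
Let $(\Omega,\mathcal F,\P,(\theta_t))$ be the canonical space of $\xi$ with its time shifts, and put $\cL=\partial_t-\partial_x^2$. Let $X,Y,Q$ be the stationary mean-zero solutions of
$$\cL X=\sqrt2\,\partial_x\xi,\qquad\cL Y=\partial_x\Gamma(X,X),\qquad\cL Q=\partial_xX .$$
The enhanced noise $\mathbb X$ consists of $X$, $Y$, $Q$, the matrix $Q\circ X$, and finitely many further stationary processes. For every $\kappa\in(0,1/20]$, the first four are continuous in time with values in $\cC^{-1/2-\kappa}$, $\cC^{-\kappa}$, $\cC^{1/2-\kappa}$ and $\cC^{-\kappa}$. We write $\|\mathbb X\|_I$ for the sum of the norms of all components over a time interval $I$.

\begin{theorem}[Local theory \cite{GP17,FH17}]\label{th:local}
The following hold.
\begin{enumerate}
\item[(i)] The norm $\|\mathbb X\|_{[0,1]}$ has moments of all orders, and $\mathbb X$ is the limit in probability of the enhancements of spatial mollifications of $\xi$.
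\item[(ii)] On a $\theta$-invariant set of full measure, \eqref{SBE} has a unique maximal solution for every starting time, every $u_0\in E$ and every $\zeta\in L^\infty_{\rm loc}(\R;\cC^{-1/20})$. It depends continuously on $(u_0,\zeta,\mathbb X)$ and is the classical solution if the noise is smooth in space. After the starting time it is continuous with values in $\cC^{-1/2-\kappa}$ for every $\kappa>0$. If its lifetime is finite, it is unbounded in $E$. For $\zeta=0$ the solutions form a local RDS $\varphi$.
\item[(iii)] There is $q\ge1$, independent of $\kappa$, with the following property. Suppose that $R\ge2$ bounds $\|u(s)\|_E$, $\|\mathbb X\|_{[s,s+1]}$ and $\sup_t\|\zeta(t)\|_{\cC^{-1/20}}$. Then for $0<t-s\le R^{-q}$ the solution exists, $\|u(t)\|_E\le R^q$, and
$$\|(u-X-Y)(t)\|_{\cC^{1/3}}\le\big(R/(t-s)\big)^q .$$
If $\tilde u$ is a second such solution, with perturbation $\tilde\zeta$, and $w=\tilde u-u$, then the same bound holds for $\|w^\sharp(t)\|_{\cC^{2/3}}$, where $(w^\sharp)^b=w^b-2\sum_{c,e}\Gamma^b_{ce}\,w^c\prec Q^e$.
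\item[(iv)] The difference solves $\cL w=\partial_x\big(\Gamma(u+\tilde u,w)+\tilde\zeta-\zeta\big)$. The only non-classical part of the product is
\begin{equation}\label{reso}
X^a\circ w^b=X^a\circ(w^\sharp)^b+2\sum_{c,e}\Gamma^b_{ce}\big(\mathsf C(w^c,Q^e,X^a)+w^c\,(Q^e\circ X^a)\big).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Part (iii) records the polynomial bounds from the fixed point argument, run with fixed regularity exponents. The references take $\zeta=0$. Their argument includes $\zeta$, because the two most regular trees in $\mathbb X$ enter it only as additive sources of class $\cC^{4/5}$, and $\cL^{-1}\partial_x\zeta$ can be added to either of them.
\end{remark}

We enlarge the probability space by an independent random variable with law $\mu$. Let $\bar u$ be the solution with $\zeta=0$ that starts from it at time $-1$. Let $P_\ell$ be the Fourier multiplier with symbol $\vartheta(k/\ell)$, where $\vartheta:\R\to[0,1]$ is smooth, even, supported in $[-1,1]$ and equal to $1$ near $0$.

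\begin{theorem}[Equilibrium solution {\cite[Theorem 1.3 and Section 5]{FH17}}]\label{th:equil}
Almost surely $\bar u$ is global, and $\bar u(t)$ has law $\mu$ for every $t\ge-1$. If $Z=Z^\ell$ solves
\begin{equation}\label{Gal}
\cL Z=P_\ell\,\partial_x\Gamma(P_\ell Z,P_\ell Z)+\sqrt2\,\partial_x\xi,\qquad Z(-1)=\bar u(-1),
\end{equation}
then $P_\ell Z\to\bar u$ in probability in $C([-1,t];E)$ as $\ell\to\infty$, for every $t$.
\end{theorem}

\subsection{Random Attractors}
A random variable $\varrho\ge0$ is \emph{tempered} if almost surely $\log^+\varrho(\theta_t\omega)=o(|t|)$ as $|t|\to\infty$. A random subset of $E$ is tempered if it lies in a centred ball of tempered radius.

\begin{definition}[Pull-back Set Attractor]\label{def:attr}
A random compact set $A$, measurable with respect to the past of the noise, is a \emph{pull-back set attractor} if $\varphi(t,\omega,A(\omega))=A(\theta_t\omega)$ and, for every tempered random closed set $D$, the Hausdorff semi-distance from $\varphi(t,\theta_{-t}\omega,D(\theta_{-t}\omega))$ to $A(\omega)$ tends to zero almost surely.
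\end{definition}

\begin{theorem}[\cite{CF94,FS96}]\label{th:attr}
Let $\varphi$ be a global continuous RDS. Let $B$ be a tempered random compact set, measurable with respect to the past. Suppose that for every tempered $D$, almost surely, $\varphi(t,\theta_{-t}\omega,D(\theta_{-t}\omega))\subset B(\omega)$ for all large $t$. Then there is a pull-back set attractor contained in $B$.
\end{theorem}

\section{Strong Completeness and Existence of a Set Attractor (Proof of Theorems \ref{thA} and \ref{thB})}\label{sec:reduction}

\subsection{A key estimate}
The blocks of white noise have size about $M^{1/2}$. We measure a solution by its norm and by the dissipation of the part that exceeds this size.

\begin{definition}[Tame Solution]\label{def:tame}
Let $V\ge1$. A solution $u$ is \emph{$V$-tame} on a compact interval $I$ if it is defined on $I$ and
\begin{align}
\sup_{t\in I}\|u(t)\|_{\cC^{-1/2-\kappa}}&\le V,\label{T1}\\
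M\,\big\|\big(|u_j|-V^\kappa M^{1/2+\kappa}\big)_+\big\|_{L^2(I\times\T)}&\le V\qquad\text{for all }j.\label{T2}
\end{align}
\end{definition}
Tameness is preserved when $V$ increases or $I$ shrinks.

\begin{proposition}\label{prop:key}
There are $\kappa,\beta>0$ and events $\Omega_U\subset\Omega$, $U\ge2$, with $\P(\Omega_U^c)\le C_kU^{-k}$ for every $k$, such that the following hold. Put
$$\sigma=U^{-\kappa},\qquad T=2+\lceil2\log U\rceil .$$
Let $\omega\in\Omega_U$, and let $u$ be a maximal solution of \eqref{SBE} with $\sup_t\|\zeta(t)\|_{\cC^{-1/20}}\le U^\beta$.
\begin{enumerate}
\item[(i)] If $u$ starts at a time $s_0\in[0,1]$ and $\|u(s_0)\|_E\le U^\beta$, then $u$ is $U^{0.99}$-tame on $[s_0+\sigma,s_0+2\sigma]\subset[0,2]$.
\item[(ii)] If $u$ is $U^{0.99}$-tame on some interval $[s,s+\sigma]\subset[0,2]$, then it is $U$-tame on $[s,T+1]$ and $U^{0.98}$-tame on $[T,T+1]$.
\end{enumerate}
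\end{proposition}

\subsection{Proof of Theorems \ref{thA} and \ref{thB}}
For $m\ge1$ let $U_m=\exp((99/98)^m)$, so that $U_{m+1}^{0.98}=U_m^{0.99}$. The corresponding times $T_m$ satisfy $\sum_{i\le m}T_i\lesssim\log U_m$. Let $L(\omega)$ be the least positive integer such that
$$\theta_k\omega\in\Omega_{U_m}\qquad\text{for all }k\in\Z\text{ and }m\ge1\text{ with }U_m\ge L+|k|.$$
For integers $r\ge1$ we have $\P(L>r)\le\sum_{m:\,U_m\ge r}(2U_m+1)\P(\Omega_{U_m}^c)$. Hence $L$ has moments of all orders.

\begin{proof}[Proof of Theorem \ref{thA}]
Let $L(\omega)<\infty$. Fix a starting time in $[k,k+1]$, an initial condition, a perturbation and a finite time horizon. We may set $\zeta=0$ outside the time interval under consideration. For all large $m$, both parts of Proposition \ref{prop:key} apply to $\theta_k\omega$ with $U=U_m$. So the solution exists up to time $k+T_m+1$, which tends to infinity with $m$.
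\end{proof}

The resulting bounds are uniform over bounded sets of initial conditions, starting times and final times. By continuity, such boundedness can be tested on countably many data. It therefore defines a $\theta$-invariant event of full measure, to which we restrict $\Omega$.

\begin{proof}[Proof of Theorem \ref{thB}]
Let $u$ start from $u_0$ at a time $s_0<-C_*(1+\log^+\|u_0\|_E)$, where $C_*\ge2$ is a large constant. We claim that
\begin{equation}\label{absorb}
\sup_{r\in[0,1]}\|u(r)\|_{\cC^{-1/2-\kappa}}\lesssim L^2 .
\end{equation}
Let $m(k)$ be the least $m$ with $U_m\ge L+|k|$, so that $U_{m(k)}\lesssim(L+|k|)^2$. Let $m_*$ be the least $m$ with $U_m^\beta\ge\|u_0\|_E$. Define
$$k_0=\lfloor s_0\rfloor,\quad m_0=m_*\vee m(k_0),\qquad k_{i+1}=k_i+T_{m_i},\quad m_{i+1}=(m_i-1)\vee m(k_{i+1}).$$
By induction, Proposition \ref{prop:key}(ii) applies to $\theta_{k_i}\omega$ with $U=U_{m_i}$ for every $i$. Its hypothesis comes from part (i) when $i=0$, and from the previous step, with $s=0$, when $i\ge1$. If $i^*$ is the last index with $k_{i^*}\le0$, then the left side of \eqref{absorb} is at most $U_{m_{i^*}}$.

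Suppose that $m_i>m(k_i)$ for all $i\le i^*$. Then $m_i=m_*-i$ for these $i$, so $|k_0|\lesssim\log U_{m_*}\lesssim1+\log^+\|u_0\|_E$. This is impossible if $C_*$ is large. Hence there is a last $i\le i^*$ with $m_i=m(k_i)$. From $i$ to $i^*$ the levels drop by one in each step, which gives
$$|k_i|\lesssim\log U_{m_i}\lesssim1+\log(L+|k_i|).$$
Thus $|k_i|\lesssim L$ and $U_{m_{i^*}}\le U_{m_i}\lesssim L^2$. This proves \eqref{absorb}.

Let $\varrho(\omega)$ be the supremum of $\|\varphi(t,\theta_{-t}\omega,u_0)\|_{\cC^{-1/2-\kappa}}$ over all $u_0$ and all $t>2C_*(1+\log^+\|u_0\|_E)$. By lower semicontinuity it is a countable supremum, so it is measurable with respect to the past. By \eqref{absorb}, $\sup_{r\in[0,1]}\varrho(\theta_r\omega)\lesssim L(\omega)^2$. So $\varrho$ has all moments, and it is tempered by the Borel--Cantelli lemma. Up to a constant factor this is (a).

The ball of radius $\varrho(\omega)$ in $E\cap\cC^{-1/2-\kappa}$ has compact closure in $E$ and absorbs every tempered set. Theorem \ref{th:attr} gives (b).
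\end{proof}

\section{Tail Bounds for Forced Equilibrium Solutions}\label{sec:tails}
Let $f$ be a deterministic step function of time, compactly supported in $[0,\infty)$, whose values are mean-zero trigonometric polynomials. Let $u^f$ solve \eqref{SBE} with $\partial_x\zeta=f$ and $u^f(-1)=\bar u(-1)$. For a constant $\Theta$ put
$$e_j(u)=\big\|\big(|u_j|-\Theta M^{1/2+\kappa}\big)_+\big\|_{L^2(\T)}.$$

\begin{lemma}\label{lem:tails}
There are $\Theta,c>0$, depending on $\kappa$ but not on $f$, such that the following holds. Almost surely $u^f$ is global. For $0\le s\le t$, all $j$, and
$$H=1+\int_0^\infty e^{-(s-r)_+/2}\|f(r)\|_{L^2}\,\dd r,$$
we have
\begin{align}
\E\exp\big(c\,\|u^f(t)\|^2_{\cC^{-1/2-\kappa}}\big)&\le2e^{H^2/2},\label{tail1}\\
\E\exp\Big(\frac{M^2}8\int_s^te_j(u^f(r))^2\,\dd r\Big)&\le e^{H^2/2+t-s}.\label{tail2}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1 -- Reduction to Finite Dimensions:} Adding $f$ amounts to a Cameron--Martin shift of $\xi$. For mollified noise, the forced solution is the unforced solution driven by the shifted noise. The shifted law is equivalent to $\P$, so this identity passes to the limit by Theorem \ref{th:local}(i),(ii). By Theorem \ref{th:equil}, $u^f$ is global and is the limit in probability of $P_\ell Z$, where $Z$ now solves \eqref{Gal} with $f$ added. By Fatou's lemma it suffices to prove the bounds for $P_\ell Z$ and large $\ell$.

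We keep only the modes $0<|k|\le\ell$, which solve a finite-dimensional SDE, and again write $\mu$ for the standard Gaussian measure. The drift $B(Z)=P_\ell\partial_x\Gamma(P_\ell Z,P_\ell Z)$ is orthogonal to $Z$ by \eqref{Tri}. It is divergence free, because in the Fourier basis the diagonal entries of its derivative involve only the vanishing mean of $Z$. So $B\cdot\nabla$ is antisymmetric in $L^2(\mu)$. The Ornstein--Uhlenbeck part has the Dirichlet form
$$\mathcal E(\chi)=\int\|\partial_x\nabla\chi\|_{L^2}^2\,\dd\mu\ge\Ent_\mu(\chi^2),$$
where we used the Gaussian logarithmic Sobolev inequality $\Ent_\mu(\chi^2)\le2\int\|\nabla\chi\|_{L^2}^2\dd\mu$.

\textbf{Step 2 -- A Feynman--Kac Bound:} For continuous $\phi\ge1$ and $\mathcal V\ge0$ we show that
\begin{equation}\label{FK}
\E\Big[\phi(Z(t))\,e^{\int_s^t\mathcal V(Z(r))\dd r}\Big]\le\|\phi\|_{L^3(\mu)}\,e^{H^2/2+\gamma(t-s)},
\end{equation}
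where $\gamma=\sup\{\int\mathcal V\chi^2\dd\mu-\frac12\mathcal E(\chi):\int\chi^2\dd\mu=1\}$. By approximation, we may take $\phi$ and $\mathcal V$ smooth and constant outside a compact set. We may also multiply $B$ by a radial cutoff, which preserves antisymmetry. Put
$$a(r)=\frac{e^{(s-r)_+/2}}H,\qquad p(r)=2+\int_{-1}^re^{-(r-r')}a(r')\|f(r')\|_{L^2}\,\dd r'.$$
Then $\dot p=a\|f\|_{L^2}-(p-2)$, and $2\le p(r)\le3$ for $r\ge s$.

Let $\phi_r$ solve the backward Kolmogorov equation with potential $\mathcal V\mathbf 1_{r\ge s}$ and terminal value $\phi_t=\phi$. With $\chi=(\phi_r/\|\phi_r\|_{L^p(\mu)})^{p/2}$, Gaussian integration by parts gives
\begin{align*}
\frac{\dd}{\dd r}\log\|\phi_r\|_{L^{p(r)}(\mu)}={}&\frac{\dot p}{p^2}\Ent_\mu(\chi^2)+\frac{4(p-1)}{p^2}\mathcal E(\chi)\\
&-\frac1p\int\langle f,Z\rangle\chi^2\dd\mu-\mathbf 1_{r\ge s}\int\mathcal V\chi^2\dd\mu .
\end{align*}
The entropy inequality yields
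$$\frac1p\int\langle f,Z\rangle\chi^2\dd\mu\le\frac{a\|f\|_{L^2}}{p^2}\Ent_\mu(\chi^2)+\frac{\|f\|_{L^2}}{2a}.$$
Hence the derivative is at least
$$\frac{3p-2}{p^2}\mathcal E(\chi)-\mathbf 1_{r\ge s}\int\mathcal V\chi^2\dd\mu-\frac{\|f\|_{L^2}}{2a}\ge-\gamma\mathbf 1_{r\ge s}-\frac{\|f\|_{L^2}}{2a}.$$
Since $\int\|f\|_{L^2}/a\,\dd r\le H^2$ and $Z(-1)$ has law $\mu$, integration over $[-1,t]$ proves \eqref{FK}.

\textbf{Step 3 -- Choice of the Observables:} White noise is the sum of a copy of $P_\ell Z$ and an independent centred Gaussian. So the $\mu$-expectation of a convex function of $P_\ell Z$ is at most its value for white noise. Taking $\mathcal V=0$ in \eqref{FK} and using Fernique's theorem gives \eqref{tail1}.

For \eqref{tail2}, take $\phi=1$ and $\mathcal V=M^2e_j(P_\ell Z)^2/8$. This function depends only on modes with $|k|\ge3M/4$. Apply the entropy inequality and the logarithmic Sobolev inequality in these modes, with the others frozen. This gives $\gamma\le M^2\log\int e^{e_j^2/8}\dd\mu$, where $\mu$ is now white noise.

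By Fernique's theorem in $\cC^{-1/2-\kappa/2}$, we have $\pi_j:=\mu(e_j>0)\le C\exp(-c'\Theta^2M^\kappa)$. Choose $\Theta$ so large that $\pi_j\le1/2$ and $2M^2\pi_j^{1/2}\le1$ for all $j$. The function $e_j$ is $1$-Lipschitz in $L^2$ and has median $0$. Gaussian concentration gives $\mu(e_j>r)\le e^{-r^2/2}$, and so $\int e^{e_j^2/4}\dd\mu\le2$. By Cauchy--Schwarz, $\int e^{e_j^2/8}\dd\mu\le1+2\pi_j^{1/2}$. Thus $\gamma\le1$.
\end{proof}

\section{Regularity of Tame Solutions}\label{sec:reg}

\subsection{Conventions and Rough Bounds}
From now on $U$ is large, and
$$\delta=\tfrac1{100},\qquad K=U^{2+\delta},\qquad\Lambda=U^{1+2\delta},\qquad\tau=1/\lceil U^{30}\rceil,\qquad\beta=\kappa/(10q^2).$$
We write $a\lessapprox b$ if $a\le U^{C\kappa}b$ for all $U\ge U_0(\kappa)$, with $C$ \emph{independent of $\kappa$}. Finitely many such constants $C$ occur, and $\kappa$ is chosen last, small compared with all of them.

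We write $\|\cdot\|_p$ for the norm of $L^p(I\times\T)$, where $I$ is the time interval under discussion. Since $|I|\lesssim\log U$, we have $\|\cdot\|_p\lessapprox\|\cdot\|_{p'}$ for $p\le p'$.

Let $\Omega^1_U$ be the event that $\|\mathbb X\|_{[-1,T+3]}\le U^\beta$ and that $\|\bar u(t)\|_E\le U^\beta$ at all multiples $t\in[-1,T+2]$ of $U^{-\beta q}/2$. By Theorems \ref{th:local}(i) and \ref{th:equil}, its complement has probability $O(U^{-k})$ for every $k$. We work on $\Omega_U^1$. Theorem \ref{th:local}(iii) with $R=U^\beta$ gives, on $[0,T+2]$,
\begin{equation}\label{ubar}
\|\bar u\|_{\cC^{-1/2-\kappa}}+\|Q\|_{\cC^{1/2-\kappa}}+\|Q\circ\bar u\|_{\cC^{-\kappa}}\le U^{\kappa/2},
\end{equation}
where $Q\circ\bar u=Q\circ X+Q\circ(\bar u-X)$.

Fix $s\ge0$ and $t^*\in[s+\sigma/2,T+1]$. We call $u$ \emph{admissible} if it is $U$-tame on $[s,t^*]$ and solves \eqref{SBE} with an additional mean-zero force $f$, where
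$$\sup_t\|\zeta\|_{\cC^{-1/20}}\le U^\beta,\qquad\int\|f\|_{L^2}\,\dd t\le U,\qquad\sup_t\|f\|_{L^2}\le U^{32},$$
and $f_j=0$ for $M>16K$. In particular, $\bar u$ is admissible.

Apply Theorem \ref{th:local}(iii) with $R=U^{33}$ from time $t-R^{-q}$. We obtain $q_1\ge1$, independent of $\kappa$, such that every difference $w$ of admissible solutions satisfies
\begin{equation}\label{crude}
\|w(t)\|_{\cC^{1/3}}+\|w^\sharp(t)\|_{\cC^{2/3}}\le U^{q_1},\qquad t\in[s+\sigma/4,t^*].
\end{equation}
Let $J=\lceil100q_1\log_2U\rceil$. By \eqref{crude}, $\sum_{j>J}\|w_j\|_\infty\le U^{-30q_1}$, so these blocks are negligible. For $j\le J$ we have $M^\kappa\lessapprox1$, and a sum over such $j$ is $\lessapprox$ its largest term. Put
$$S_p(w)=\max_{j\le J}M^{1/2}\|w_j\|_p .$$

\begin{lemma}\label{lem:prod}
Let $w$ be a difference of admissible solutions, let $I\subset[s+\sigma/4,t^*]$, and let $F=2\Gamma(\bar u,w)\pm\zeta$ with $\zeta$ as above. For $1\le p\le\infty$ and all $j$,
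$$\|F_j\|_p\lessapprox M^{1/2+\kappa}\|w\|_p+S_p(w)+M^{1/20}.$$
\end{lemma}
\begin{proof}
The last term bounds $\zeta_j$. By \eqref{ubar}, the first term bounds the blocks of both paraproducts of $\bar u$ and $w$. For the resonant product, write $\bar u=\bar u^<+\bar u^>$ with $\bar u^<=\sum_{i\le J-2}\bar u_i$. Then $\|\bar u^<\circ w\|_p\lessapprox S_p(w)$.

Formula \eqref{reso} is a classical identity if $X$ is replaced by $\bar u-X$ or by $\bar u^<$. By linearity it holds for $\bar u^>$, with $Q\circ\bar u^>=Q\circ\bar u-Q\circ\bar u^<$. We have $\|\bar u^>\|_{\cC^{-3/5}}\lessapprox2^{-J/10}$. By \eqref{comm} and \eqref{crude}, the terms with $w^\sharp$ and $\mathsf C$ are therefore bounded by $1$.

Finally, \eqref{ubar} gives $\|Q\circ\bar u^<\|_{L^\infty}\lesssim U^\kappa\sum_{i\le J}2^{2\kappa i}\lessapprox1$, so that $\|Q\circ\bar u^>\|_{\cC^{-\kappa}}\lessapprox1$. Hence
\[\|\Delta_j(w\,(Q\circ\bar u^>))\|_p\lessapprox M^\kappa\|w\|_p+\sum_i2^{\kappa i}\|w_i\|_p\lessapprox M^\kappa\|w\|_p+1.\qedhere\]
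\end{proof}

\subsection{Improved Bounds}
The exponent $q_1$ is far too large for our purpose. The next lemma uses the equation to replace it by explicit exponents.

\begin{lemma}\label{lem:reg}
Let $u$ be admissible and $y=u-\bar u$. On $I=[s+\sigma/2,t^*]$ the following hold.
\begin{enumerate}
\item[(i)] $\|y\|_\infty\lessapprox UK^{1/2}$ and $S_\infty(y)\lessapprox UK$.
\item[(ii)] $\|y\|_6\lessapprox K^{1/2}$ and $S_2(y)\lessapprox\Lambda$.
\item[(iii)] $y=v+r$, where $\|\partial_xv\|_2\lessapprox U$, $\|v\|_\infty\lessapprox UK^{1/2}$ and $\|r\|_3\lessapprox\Lambda^{1/2}$.
\item[(iv)] $\big\|y(t)-y(t')-\int_{t'}^tf\big\|_{L^2}\le U^{-1}$ whenever $t,t'\in I$ and $|t-t'|\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\le J$, let $r^j$ be the pointwise projection of $y_j$ onto the centred ball of radius $2U^\kappa M^{1/2+\kappa}$ in $\R^d$, and let $v^j=y_j-r^j$. Both are bounded pointwise by $|y_j|$. Tameness and \eqref{ubar} give $\|v^j\|_2\le U/M$ and, by interpolation,
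\begin{equation}\label{split}
\|y_j\|_\infty\lessapprox UM^{1/2},\qquad\|r^j\|_\infty\lessapprox M^{1/2},\qquad\|v^j\|_p\lessapprox UM^{1/2-3/p}\quad(2\le p\le\infty).
\end{equation}

\textbf{Step 1 -- A Recursive Inequality:} We have $\cL y=\partial_x(F+\Gamma(y,y))+f$ with $F=2\Gamma(\bar u,y)+\zeta$. Take norms over $[a,t^*]$, where $a\ge s+\sigma/4$, and mark norms over $[a+\sigma^2,t^*]$ by a prime. Write $S_p=S_p(y)$. For $U\le M\le2^J$ and $p\ge2$, Duhamel's formula from time $a$ and Lemma \ref{lem:prod} give
\begin{equation}\label{Duh}
M^{1/2}\|y_j\|_p'\lessapprox M^{-1/2}\big(\|\Delta_j\Gamma(y,y)\|_p+S_p\big)+\|y\|_p+UM^{1-3/p}\mathbf 1_{M\le16K}+1 .
\end{equation}
Here the initial value is damped by the factor $e^{-cU^2\sigma^2}$. The force is handled by Minkowski's inequality and $\|e^{t\partial_x^2}\Delta_jh\|_p\lesssim M^{1/2-3/p}\|h\|_{L^2}$. Two blocks of index below $j-3$ do not contribute to block $j$, so for $1/p=1/p_1+1/p_2$,
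\begin{equation}\label{quad}
\|\Delta_j\Gamma(y,y)\|_p\lessapprox\|y\|_{p_1}\max_{j-3\le i\le J}\|y_i\|_{p_2}+1 .
\end{equation}

In each of the next three steps we prove an inequality $S_p'\lessapprox D+U^{-\delta/4}S_p$ with some $D\ge1$. Initially $S_p\le U^{60q_1}$, by \eqref{crude}. A bounded number of iterations therefore gives $S_p\lessapprox D$. Altogether the left endpoint advances by $O(\sigma^2)$, which is less than $\sigma/4$.

\textbf{Step 2 -- The Case $p=\infty$:} Let $S=S_\infty+UK$. By \eqref{split},
$$\|y\|_\infty\lessapprox1+\max_{j\le J}\min(UM^{1/2},SM^{-1/2})\lesssim(US)^{1/2}.$$
For $M\le\max(16K,U^{-1-\delta/4}S)$ we have $M^{1/2}\|y_j\|_\infty\lessapprox UM\lesssim UK+U^{-\delta/4}S$. For larger $M$, \eqref{Duh} and \eqref{quad} give
$$M^{1/2}\|y_j\|_\infty'\lessapprox M^{-1}(US)^{1/2}S+M^{-1/2}S+(US)^{1/2}\lesssim U^{-\delta/4}S,$$
because $S\ge U^{3+\delta}$. Iteration proves (i).

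\textbf{Step 3 -- The Case $p=6$:} For $M\le16K$, \eqref{split} gives $\|y_j\|_6\lessapprox K^{1/2}$. Thus $\|y\|_6\lessapprox K^{1/2}+K^{-1/2}S_6$. For $M>16K$ use \eqref{Duh} and \eqref{quad} with $(p_1,p_2)=(\infty,6)$, and note that $\|y\|_\infty/K\lessapprox U^{-\delta/2}$. We get $S_6'\lessapprox K+U^{-\delta/2}S_6$. Hence $S_6\lessapprox K$ and $\|y\|_6\lessapprox K^{1/2}$.

\textbf{Step 4 -- The Case $p=2$:} For $M\le U$, \eqref{split} gives $M^{1/2}\|y_j\|_2\lessapprox U$. For $M>U$ we take $(p_1,p_2)=(6,3)$. If $j-3\le i\le J$, then $\|v^i\|_3\lessapprox U^{1/2}$. Moreover, for all $i\le J$,
\begin{equation}\label{rj}
\|r^i\|_3\lessapprox\|r^i\|_4\le\big(\|r^i\|_\infty\|y_i\|_2\big)^{1/2}\lessapprox S_2^{1/2}.
\end{equation}
Therefore
$$S_2'\lessapprox K^{1/2}+(K/U)^{1/2}S_2^{1/2}+U^{-1/2}S_2\lesssim\Lambda+U^{-\delta}S_2 .$$
Iteration completes (ii).

\textbf{Step 5 -- Conclusion:} Let $\tilde\Delta_j=\Delta_{j-1}+\Delta_j+\Delta_{j+1}$, and put $v=\sum_{j\le J}\tilde\Delta_jv^j$ and $r=y-v$. Then (iii) follows from (i), (ii), \eqref{split} and \eqref{rj}.

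By (i), the blocks of $y$ with $M>U^9$ sum to $o(U^{-1})$ in $L^\infty$, and $f$ has no such blocks. For $M\le U^9$, the equation, (i) and Lemma \ref{lem:prod} give $\|\partial_ty_j-f_j\|_\infty\le U^{21}$. Since $\tau\le U^{-30}$, this proves (iv).
\end{proof}

\section{Tracking by Finitely Many Controls (Proof of Proposition \ref{prop:key})}\label{sec:track}

\subsection{The List of Controls}
Put
$$\eps=U^{-2/3},\qquad n=U^{8/5},\qquad N=\lceil U^{9/5}\rceil,$$
and let $\Psi$ be the set of wavelet indices in the generations with $2^i\le8K$. Let $\mathcal K$ be the set of forces
$$f=\tau^{-1}\sum_{k\ge0}h_k\mathbf 1_{[t_k,t_{k+1})},\qquad t_k=t_0+k\tau,\quad t_0\in\tau\Z\cap[0,2),$$
that vanish after time $T+1$, where $h_k\in\operatorname{span}\{\psi_\lambda:\lambda\in\Psi\}$ and:
\begin{itemize}
\item $h_0$ has at most $N$ non-zero coefficients, all in $U^{-1}\Z$, and $\|h_0\|_{L^2}\le U^{0.995}$;
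\item the coefficients of $h_1,h_2,\dots$ lie in $\{0,\pm\eps\}$, and in total at most $n$ of them are non-zero. We call these \emph{kicks}.
\end{itemize}
Each non-zero coefficient is specified by a time, an index and a value, and there are polynomially many choices for each. Hence $\log|\mathcal K|\lesssim N\log U\le U^{1.81}$. Also
\begin{equation}\label{hk}
\sum_{k\ge1}\|h_k\|_{L^2}\le n\eps=U^{14/15}.
\end{equation}
In particular, every $f\in\mathcal K$ meets the conditions on the force in Section \ref{sec:reg}.

Let $\Omega^2_U$ be the event that, for every $f\in\mathcal K$, the solution $u^f$ is global and
\begin{equation}\label{good}
\max_{t\in I\cap\tau\Z}\|u^f(t)\|_{\cC^{-1/2-\kappa}}\le V,\qquad\max_{j\le J}M^2\int_Ie_j(u^f(t))^2\,\dd t\le V^2,
\end{equation}
both for $(I,V)=([0,T+1],U^{0.996})$ and for $(I,V)=([T,T+1],U^{0.95})$.

In the first case, use Lemma \ref{lem:tails} with $s=0$. Then $H^2/2\le U^{1.99}$, while $V^2=U^{1.992}$. In the second case take $s=T$. The weight of $h_0$ is then at most $1/U$, so $H^2/2\le U^{1.87}$ by \eqref{hk}, while $V^2=U^{1.9}$. Markov's inequality and a union bound show that the complement of $\Omega_U^2$ has probability at most $\exp(-c'U^{1.9})$.

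The events $\Omega^1_U$ and $\Omega^2_U$ depend on $\omega$ and on the auxiliary variable $\bar u(-1)$. Let $\Omega_U$ be the set of $\omega$ for which the section of $\Omega^1_U\cap\Omega^2_U$ has positive $\mu$-measure. For $U<U_0$ put $\Omega_U=\emptyset$. By Fubini's theorem, $\P(\Omega_U^c)\le C_kU^{-k}$. We fix $\omega\in\Omega_U$ and a point of its section. The rest of the argument is deterministic.

\subsection{Proof of Proposition \ref{prop:key}}

\begin{proof}[Proof of part (i)]
By Theorem \ref{th:local}(iii), the solution exists for a time $U^{-\beta q}\ge2\sigma$. On $[s_0+\sigma,s_0+2\sigma]$ it satisfies $|u_j|\lesssim U^\beta M^{1/2+\kappa}+U^{2q\kappa}$. For $V=U^{0.99}$, the positive part in \eqref{T2} vanishes if $M\ge U^{4q\kappa}$ and is $O(U^{2q\kappa})$ otherwise. Both conditions of tameness follow, since we may assume $6q\kappa<0.99$.
\end{proof}

\begin{proof}[Proof of part (ii)]
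Let $y=u-\bar u$. We construct $f\in\mathcal K$ such that $\tilde u=u^f$ stays close to $u$.

\textbf{Step 1 -- The Initial Correction:} Lemma \ref{lem:reg} applies to $u$ with $t^*=s+\sigma$. On $[s+\sigma/2,s+\sigma]$ it gives $\|y_j\|_2\lessapprox\Lambda M^{-1/2}$ for $j\le J$. For $M\le U$ the hypothesis gives $\|y_j\|_2\lessapprox U^{0.99}$. Hence $\|y\|_2\lessapprox U^{0.99}$.

Let $\Pi$ be the projection onto the wavelet generations with $2^i\le N/(4d)$, which have at most $N/2$ elements in total. Then $\|y-\Pi y\|_2\lessapprox\Lambda N^{-1/2}\le U^{0.12}$. By Chebyshev's inequality and Lemma \ref{lem:reg}(iv), there is $t_0\in\tau\Z\cap[s+\sigma/2,s+\sigma-\tau]$ with
$$\|y(t_0)\|_{L^2}\le U^{0.995},\qquad\|y(t_0)-\Pi y(t_0)\|_{L^2}\lessapprox U^{0.12}.$$

Among the coefficients of $y(t_0)$ with index in $\Psi$, keep the $N$ largest in absolute value and round them towards zero in $U^{-1}\Z$. This defines $h_0$. At least $N/2$ of the kept indices lie outside the range of $\Pi$. So every discarded coefficient with index in $\Psi$ is $\lessapprox U^{0.12}N^{-1/2}\le U^{-0.78}$. Consequently
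\begin{equation}\label{init}
\|y(t_0)-h_0\|_{L^2}\lessapprox U^{0.12},\qquad|\langle y(t_0)-h_0,\psi_\lambda\rangle|\le\eps/2\quad(\lambda\in\Psi).
\end{equation}

\textbf{Step 2 -- The Feedback Rule:} Put $\tilde y=\tilde u-\bar u$ and $w=\tilde u-u$. Then
$$\cL w=\partial_x(F+bw)+f,\qquad F=2\Gamma(\bar u,w)-\zeta,\qquad b=\Gamma(y+\tilde y,\cdot).$$
For $t\ge t_1$ we split $w=g+z$, where
\begin{align}
(\cL+\Lambda^2)z&=\partial_xF,&z(t_1)&=0,\label{zeq}\\
\cL g&=\partial_x(bw)+\Lambda^2z+f,&g(t_1)&=w(t_1).\label{geq}
\end{align}
Write $g_\lambda=\langle g,\psi_\lambda\rangle$. For $k\ge1$ define recursively
$$h_k=-\eps\sum_{\lambda\in\Psi:\ |g_\lambda(t_k)|\ge\eps}\operatorname{sign}(g_\lambda(t_k))\,\psi_\lambda .$$
We switch the control off for good at the first grid time $t^\dagger\ge t_1$ at which $u$ no longer exists, or time $T+1$ is reached, or the rule would bring the number of kicks above $n$. Thus $f\in\mathcal K$ in every case, and $\tilde u$ satisfies \eqref{good}.

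Let $t^*$ be the supremum of the times $t\le T+1$ such that $u$ and $\tilde u$ are $U$-tame on $[s,t]$. Then $t^*\ge t_0$, because $\tilde u=\bar u$ up to $t_0$. By Theorem \ref{th:local}(ii), both solutions extend beyond $t^*$ and are $U$-tame on $[s,t^*]$. So they are admissible.

We will show that both are even $U^{0.999}$-tame on $[s,t^*]$. This forces $t^*=T+1$. Indeed, near $t^*$ the solutions are continuous in $\cC^{-1/2-\kappa/2}$, so only finitely many blocks contribute to \eqref{T2} there. Hence $U$-tameness would persist for a short time after $t^*$.

\textbf{Step 3 -- The Controlled Solution:} For $t\in[t_k,t_{k+1}]$ with $t\le t^*$, Lemma \ref{lem:reg}(iv) and \eqref{ubar} give
\begin{equation}\label{between}
\|\tilde u(t)-\tilde u(t_k)\|_{\cC^{-1/2-\kappa}}\lesssim U^{\kappa/2}+\|h_k\|_{L^2}.
\end{equation}
On $[t_0,t^*]$, \eqref{ubar} and \eqref{crude} give
\begin{equation}\label{high}
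|u_j|,\ |\tilde u_j|\le2U^{\kappa/2}M^{1/2+\kappa}\qquad(j>J).
\end{equation}
Together with \eqref{good}, this shows that $\tilde u$ is $U^{0.997}$-tame on $[s,t^*]$. Since $u$ is $U^{0.99}$-tame on $[s,t_1]$, it follows that $t^*>t_1$.

\textbf{Step 4 -- The Effect of a Kick:} We now work on $I=[t_1,t^*\wedge t^\dagger]$. Lemma \ref{lem:reg}(iv) gives $\|w(t_1)-h_0+y(t_0)\|_{L^2}\le2/U$. By \eqref{init},
\begin{equation}\label{g1}
\|g(t_1)\|_{L^2}\lessapprox U^{0.12},\qquad|g_\lambda(t_1)|\le\eps\quad(\lambda\in\Psi).
\end{equation}
Duhamel's formula for \eqref{zeq} gives
\begin{equation}\label{zj}
\|z_j\|_p\lesssim\frac M{(M+\Lambda)^2}\|F_j\|_p .
\end{equation}
By Lemmas \ref{lem:prod} and \ref{lem:reg}(i), we have $\|b\|_\infty,\|w\|_\infty\le U^3$ and $\|z\|_\infty\le U^4$. So \eqref{geq} implies $|\dot g_\lambda-\langle f,\psi_\lambda\rangle|\le U^{10}$ for $\lambda\in\Psi$. Apart from the control, such a coefficient therefore moves by less than $\eps/4$ in one time step. By induction, $|g_\lambda|\le5\eps/4$ at the grid times in $I$, and $|g_\lambda|\le2\eps$ throughout $I$. Hence
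\begin{equation}\label{gsup}
\|g_j\|_\infty\lesssim\eps M^{1/2}\qquad(M\le K).
\end{equation}

During a kick on $\lambda$, the time average of $\operatorname{sign}(g_\lambda(t_k))\,g_\lambda$ over any initial part of the step is at least $\eps-\eps/2-\eps/4$. So each completed kick contributes at most $-\eps^2/4$ to $\int\langle f,g\rangle\,\dd t$. An unfinished kick contributes a non-positive amount.

\textbf{Step 5 -- The Energy Estimate:} The right side of \eqref{geq} lies in $L^2(I;H^{-1})$. So $g\in C(I;L^2)\cap L^2(I;H^1)$, and the energy identity holds. Let $\nu$ be the number of kicks completed in $I$, and put
$$G=U^{3/4}+\eps^{-1}\Big(\sup_{t\in I}\|g(t)\|_{L^2}+\|\partial_xg\|_2\Big).$$
By Step 4 and \eqref{g1},
\begin{equation}\label{energy}
G^2+\nu\lessapprox U^{1.58}+\eps^{-2}\int_I\Big(|\langle\partial_xg,bg\rangle|+|\langle\partial_xg,bz\rangle|+\Lambda^2|\langle g,z\rangle|\Big)\dd t .
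\end{equation}

Let $g^\lo=\sum_{M\le K}g_j$ and $g^\hi=g-g^\lo$. For all $j$ we have $\|g_j\|_2\lesssim\eps G/M$ and $\|g_j\|_\infty\lesssim\eps GM^{1/2}$. We interpolate between these bounds, using \eqref{gsup} in place of the second one when $M\le K$. This gives
\begin{equation}\label{gb}
\begin{gathered}
\|g^\lo\|_6\lessapprox\eps G^{1/3},\qquad\|g^\hi\|_2\lesssim\eps GK^{-1},\qquad\|g^\hi\|_3\lesssim\eps GK^{-1/2},\\
S_3(g)\lesssim\eps G,\qquad S_2(g)\lessapprox\eps\,(G^{2/3}+GK^{-1/2}).
\end{gathered}
\end{equation}
For the last bound we used $M^{1/2}\|g_j\|_2\lessapprox M^{1/2}\|g_j\|_3\lesssim\eps G^{2/3}$ when $M\le K$.

\emph{The term with $bg$.} Split $b=b_v+b_r$ according to Lemma \ref{lem:reg}(iii), applied to $y$ and $\tilde y$. The matrix $b_v$ is symmetric by \eqref{Tri}. Integration by parts therefore gives
\begin{align*}
\langle\partial_xg,bg\rangle={}&\langle\partial_xg,bg^\hi\rangle-\langle g^\hi,b_v\,\partial_xg^\lo\rangle+\langle\partial_xg,b_rg^\lo\rangle\\
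&-\tfrac12\langle g^\lo,(\partial_xb_v)g^\lo\rangle-\langle g^\hi,(\partial_xb_v)g^\lo\rangle .
\end{align*}
We integrate the absolute values in time and divide by $\eps^2$. By H\"older's inequality, \eqref{gb} and Lemma \ref{lem:reg}, the first two terms are $\lessapprox UK^{-1/2}G^2$. The other three are $\lessapprox\Lambda^{1/2}G^{4/3}$, $UG^{2/3}$ and $UK^{-1/2}G^{4/3}$, respectively. Since $G\ge U^{3/4}$,
\begin{equation}\label{term1}
\eps^{-2}\int_I|\langle\partial_xg,bg\rangle|\,\dd t\lessapprox\Lambda^{1/2}G^{4/3}+U^{-\delta/2}G^2 .
\end{equation}

\emph{The terms with $z$.} For $p\in\{2,3\}$ put $\cN_p(w)=\|w\|_p+\Lambda^{-1/2}S_p(w)+\Lambda^{-9/20}$. Lemma \ref{lem:prod} gives
\begin{equation}\label{Fj}
\|F_j\|_p\lessapprox(M+\Lambda)^{1/2+\kappa}\cN_p(w).
\end{equation}
With \eqref{zj}, this yields $\|z\|_p+\Lambda^{-1/2}S_p(z)\lessapprox\Lambda^{-1/2}\cN_p(w)$. Since $w=g+z$ and $\cN_p(w)$ is finite, we conclude that $\cN_p(w)\le2\cN_p(g)$. Moreover $\Lambda^{-9/20}\le\eps G^{1/3}$, so \eqref{gb} gives
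\begin{equation}\label{Np}
\begin{aligned}
\cN_3(w)&\lessapprox\eps\,(G^{1/3}+\Lambda^{-1/2}G),\\
\cN_2(w)&\lessapprox\eps\,(G^{1/3}+\Lambda^{-1/2}G^{2/3}+K^{-1/2}G).
\end{aligned}
\end{equation}
Using $\|b\|_6\lessapprox K^{1/2}\le U^{-\delta}\Lambda$ and $\|z\|_3\lessapprox\Lambda^{-1/2}\cN_3(w)$, we obtain
\begin{equation}\label{term2}
\eps^{-2}\int_I|\langle\partial_xg,bz\rangle|\,\dd t\le\eps^{-1}G\,\|b\|_6\|z\|_3\lessapprox\Lambda^{1/2}G^{4/3}+U^{-\delta}G^2 .
\end{equation}
Finally, $z$ has mean zero, and \eqref{zj} and \eqref{Fj} give $\Lambda^2\sum_jM^{-1}\|z_j\|_2\lessapprox\Lambda^{1/2}\cN_2(w)$. Therefore
\begin{equation}\label{term3}
\eps^{-2}\Lambda^2\int_I|\langle g,z\rangle|\,\dd t\lessapprox\Lambda^{1/2}G^{4/3}+G^{5/3}+(\Lambda/K)^{1/2}G^2 .
\end{equation}

Insert \eqref{term1}, \eqref{term2} and \eqref{term3} into \eqref{energy}. For small $\kappa$, the multiples of $G^2$ are absorbed on the left. Young's inequality and $\Lambda^{3/2}=U^{1.53}$ then give
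\begin{equation}\label{count}
G^2+\nu\le U^{1.59}<n .
\end{equation}
At any grid time in $I$, the rule asks for at most $\eps^{-2}\|g\|_{L^2}^2\le G^2$ new kicks. By \eqref{count}, the limit $n$ is therefore not exceeded up to time $t^*$. So $I=[t_1,t^*]$.

\textbf{Step 6 -- Completing the Proof:} By \eqref{count} and \eqref{Np}, we have $\eps G\le U^{2/15}$ and $\cN_3(w)\le U^{-1/3}$. Apply Bernstein's inequality in space and H\"older's inequality in time to \eqref{zeq}. With \eqref{Fj}, this gives
$$\|z_j\|_\infty\le CM^{4/3}(M+\Lambda)^{-4/3}\|F_j\|_3\le M^{1/2+\kappa}.$$
Since $u=\tilde u-g-z$, we obtain on $[t_1,t^*]$
\begin{equation}\label{transfer}
\begin{aligned}
\|u(t)\|_{\cC^{-1/2-\kappa}}&\le\|\tilde u(t)\|_{\cC^{-1/2-\kappa}}+CU^{2/15},\\
\big(|u_j|-(\Theta+1)M^{1/2+\kappa}\big)_+&\le\big(|\tilde u_j|-\Theta M^{1/2+\kappa}\big)_++|g_j|,
\end{aligned}
\end{equation}
where $M\|g_j\|_2\lesssim U^{2/15}$. Combine \eqref{transfer} with \eqref{good}, \eqref{between} and \eqref{high}, and use the hypothesis on $[s,t_1]$. We find that $u$ is $U^{0.999}$-tame on $[s,t^*]$. As explained in Step 2, it follows that $t^*=T+1$.

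On $[T,T+1]$ we may use \eqref{good} with $V=U^{0.95}$. There the right side of \eqref{between} is $O(U^{14/15})$, by \eqref{hk}. Now \eqref{transfer} and \eqref{high} show that $u$ is $U^{0.98}$-tame on $[T,T+1]$.
\end{proof}

\end{document}
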